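\documentclass[12pt]{article}

\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\proof}{\noindent{\bf Proof.\ }}
\newcommand{\qed}{\hfill $\square$ \bigskip}
\newcommand{\ww}{{\rm ww}}
\newcommand{\ee}{{\rm e}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cA}{{\mathcal A}}

\begin{document}

\title{Maker-Breaker Tic-Tac-Toe}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The $n^d$ game is Tic-Tac-Toe on the $d$-dimensional cube of side $n$. In its Maker-Breaker version, Maker tries to occupy a whole line and Breaker only tries to stop him. The weak win number $\ww(n)$ is the smallest dimension in which Maker succeeds. Beck placed its order of magnitude between $n^2/\log n$ and $n^2$ and asked which of the two is closer to the truth. We prove that $\ww(n)=(1+o(1))\,n^2/(2\log_2 n)$. Breaker's strategy removes pairs of cells from the board during the game, defends them by pairing, and follows a potential of Erd\H os-Selfridge type on the residual board. We also prove the pairing conjecture of Hales and Jewett: the $n^d$ game has a pairing draw if and only if it has at least twice as many cells as lines.
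\end{abstract}

\noindent {\bf Key words:} Maker-Breaker game; Tic-Tac-Toe; weak win number; residual board; pairing strategy

\medskip\noindent
{\bf AMS Subj.\ Class:} 05C57, 05C65, 91A46

\section{Introduction}
\label{sec:intro}

In a {\em Maker-Breaker game} two players alternately claim free vertices of a hypergraph, with Maker moving first. He wins by claiming a whole edge, and Breaker wins if she claims a vertex in every edge. Her two basic tools are the pairing strategies of Hales and Jewett~\cite{hales-1963} and the potential of Erd\H os and Selfridge~\cite{erdos-1973}. The theory is presented in the books~\cite{beck-2008, hefetz-2014} and in the survey~\cite{krivelevich-2014}.

The motivating example of the theory is the {\em $n^d$ game}, whose board is $[n]^d$ and whose edges are the lines of $n$ cells. The {\em weak win number} $\ww(n)$ is the smallest $d$ for which Maker wins this game. The best bounds known to us are those of Beck~\cite[Sections 12 and 34]{beck-2008},
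\begin{equation}
\label{eq:beck}
(1+o(1))\,\frac{n^2}{16\log_2 n}\le \ww(n)\le (1+o(1))\,\frac{\ln 2}{2}\,n^2\,,
\end{equation}
who asked which of the two orders of magnitude is closer to the truth. We answer the question and also find the constant:
$$\ww(n)=(1+o(1))\,\frac{n^2}{2\log_2 n}\,.$$
Hence neither bound in~\eqref{eq:beck} is sharp.

An older problem asks when Breaker can win by pairing alone. For this the board must have at least twice as many cells as lines, that is, $n\ge 2/(2^{1/d}-1)\approx 2.885\,d$. The conjecture that this condition is sufficient goes back to~\cite{hales-1963} and is discussed in~\cite{beck-2008, golomb-2002}. Hales and Jewett found pairings for $n\ge 3^d-1$, and an argument of Schroeppel gives them for $n\ge 3d$, see again~\cite{beck-2008, golomb-2002}. For large $d$, the lower bound in~\eqref{eq:beck} shows that Breaker wins in the whole conjectured range, but it does not give a pairing. We prove the conjecture for all $n$ and $d$.

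Our strategy for Breaker resembles the method of residual graphs, which Gledel, Ir\v si\v c, and Klav\v zar~\cite{gledel-2019} developed for the Maker-Breaker domination game. They repeatedly remove pairs of vertices which the defending player can handle by pairing, and let that player answer separately in the pairs and in the residual graph. They also apply the Erd\H os-Selfridge Criterion to an auxiliary hypergraph. In our strategy the pairs are removed during the game, and a potential on an auxiliary family guarantees that a pair is available whenever a line needs one. The closest earlier strategy is Beck's BigGame-SmallGame decomposition~\cite{beck-2008}. Splitting the board during the game and putting a potential on unions of lines are both his ideas. The new features are that our strategy loses no constant factor in the exponent, and that the sharp degree condition is needed only on a small part of each line.

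The next section fixes the notation and states the results we quote. In Section~\ref{sec:residual} we use residual boards to prove a general criterion for Breaker's win. In Section~\ref{sec:ww} we apply it to the $n^d$ game and give a matching strategy for Maker. The pairing conjecture is proved in Section~\ref{sec:pairings}, and some open problems close the paper.

\section{Preliminaries}
\label{sec:prelim}

Throughout, $n\ge 2$ and $m=\lfloor n/2\rfloor$. The elements of $[n]^d$ are {\em cells}. A {\em line} $\ell$ is a set of cells $\ell(1),\ldots,\ell(n)$ along which every coordinate is constant, or runs through $1,\ldots,n$, or runs through $n,\ldots,1$. The non-constant coordinates are {\em active}, and there must be at least one of them. There are $((n+2)^d-n^d)/2$ lines. Different lines span different straight lines of $\mathbb R^d$, so they share at most one cell.

For $i\in[m]$, the set of values $\{i,n+1-i\}$ is the {\em class} $i$. If $n$ is odd, the {\em middle value} $(n+1)/2$ belongs to no class. We call $\ell(i)$ and $\ell(n+1-i)$ the {\em cells of class $i$} of $\ell$, and for odd $n$ the remaining cell is its {\em middle cell}. Let $s(\ell)$ be the number of active coordinates of $\ell$, and let $b_i(\ell)$ be the number of its constant coordinates with a value in class $i$.

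\begin{fact}
\label{fact:lines}
Let $x$ be a cell and $\emptyset\ne S\subseteq[d]$. If the values $x_t$, $t\in S$, lie in one class, then exactly one line through $x$ has $S$ as its set of active coordinates. If they all equal the middle value, then there are $2^{|S|-1}$ such lines.
\end{fact}

Indeed, we may fix the direction of one active coordinate. The directions of the others are determined by $x$ in the first case and are arbitrary in the second.

We identify a hypergraph with its set of edges, and take the union of the edges as the board. We use the standard monotonicity properties of Maker-Breaker games, see~\cite{hefetz-2014} and compare the No-Skip Lemma of~\cite{gledel-2019}. A player who can win by skipping some moves can also win without skipping. If Maker wins on a subfamily of $\cF$, then he wins on $\cF$. If Breaker wins after the edges of $\cF$ are replaced by subsets of them, then she wins on $\cF$.

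A {\em pairing} of $\cF$ is a family of disjoint pairs of vertices such that every edge contains one of the pairs. Given a pairing, Breaker wins by always claiming the mate of Maker's vertex. We need the following well-known consequence of Hall's theorem.

\begin{lemma}
\label{lem:hall}
Suppose that every edge of $\cF$ distributes non-negative weights of sum $2$ among its vertices, and that every vertex receives total weight at most $1$. Then $\cF$ has a pairing.
\end{lemma}

\proof
Any $j$ edges distribute weight $2j$, so their union has at least $2j$ vertices. Now apply Hall's theorem to two copies of each edge.
\qed

Two further results will be quoted. The first is Beck's criterion for Maker, see also~\cite[Theorem 1.2]{beck-2008}.

\begin{theorem}[Beck~\cite{beck-1981}]
\label{thm:maker}
Let $\cF$ be an $n$-uniform hypergraph with board $V$ in which any two edges share at most one vertex. If $|\cF|>2^{n-3}|V|$, then Maker wins on $\cF$.
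\end{theorem}

\begin{theorem}[Szemer\'edi and Trotter~\cite{szemeredi-1983}]
\label{thm:ST}
There is an absolute constant $C$ such that for every finite $U\subseteq\mathbb R^d$ and every $j\ge 2$, at most $C(|U|^2/j^3+|U|/j)$ straight lines contain $j$ or more points of $U$.
\end{theorem}

The latter theorem is usually stated in the plane, and the general case follows by a generic projection. It was applied to a different line game in~\cite{beck-1982}.

\section{Residual boards}
\label{sec:residual}

A finite hypergraph is {\em geometric} if its edges are finite collinear sets of at least two points in some $\mathbb R^d$, and different edges span different straight lines. In this section and the next we set
$$r=\lceil n^{9/10}\rceil$$
and assume that $n$ is larger than a suitable absolute constant.

\begin{theorem}
\label{thm:criterion}
Let $\cF$ be a geometric hypergraph such that
\begin{enumerate}
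\item[(i)] $|\cF|\le 2^{2n^2}$, and $n-3r\le |e|\le n$ for every edge $e$,
\item[(ii)] every point lies in at most $2^{4n^2/r}$ edges, and
\item[(iii)] every edge $e$ has a subset $e^\circ$ of at least $3r$ points, and every point lies in $e^\circ$ for at most $2^{n-12r}$ edges $e$.
\end{enumerate}
Then Breaker wins on $\cF$.
\end{theorem}

We call the points of $e^\circ$ the {\em light points} of $e$. Breaker will give an edge a pair when Maker comes close to filling it. At first the pair may be placed only on light points. The other points may have very large degree, and an edge is permitted to use them only after Maker has claimed one of its light points. These permissions are recorded by tickets, and the potential keeps the tickets from piling up.

\medskip
\proof
Let $V$ be the board and set
$$\lambda=2-\frac1n,\quad \theta=2^{2r},\quad \rho=2^{5r/2},\quad K=2^{7n^2},\quad \kappa_1=n-9r,\quad \kappa_2=n-6r\,.$$
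Note that $2^{j-1}\le\lambda^j\le 2^j$ for $0\le j\le n$.

At every moment $V$ is partitioned into sets $R$, $M$, $B$, and a number of pairs. The set $R$ is the {\em residual board}. It consists of free points, and initially $R=V$. The sets $M$ and $B$ consist of the points that Maker and Breaker, respectively, have claimed from the residual board. Each pair belongs to an edge that contains it. Moves made inside the pairs change none of $R$, $M$, $B$. An edge is {\em open} if it is disjoint from $B$ and has not been given a pair.

\medskip\noindent
{\bf Tickets.} A {\em ticket} $\tau$ of an edge $e$ has a {\em support} $T(\tau)\subseteq e$ and a {\em target} $\kappa(\tau)\in\{\kappa_1,\kappa_2\}$, and it is {\em posted} at a fixed set of points of $e$. Tickets are never withdrawn. For a set $F$ of tickets, let $T(F)$ be the union of their supports and $\kappa(F)$ the sum of their targets. The current {\em weight} of $F$ is
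$$w(F)=\begin{cases}
\lambda^{|T(F)\cap M|-\kappa(F)}; & T(F)\cap B=\emptyset,\\
0; & \text{otherwise}.
\end{cases}$$
We write $w(\tau)$ for $w(\{\tau\})$. Then $w(\emptyset)=1$, and $w(F\cup\{\tau\})\le w(F)w(\tau)$ for $\tau\notin F$. The {\em load} $L(v)$ of a point $v$ is the sum, over all tickets posted at $v$, of the weight that the ticket had when it was issued. For $A\subseteq V$ let $L(A)=\sum_{v\in A}L(v)$.

Before the game starts, every edge $e$ is issued its {\em first ticket}. It has support $e$ and target $\kappa_1$, and is posted at the points of $e^\circ$. By (iii), every load is then at most $2^{n-12r}\lambda^{-\kappa_1}\le 2^{1-3r}$.

\medskip\noindent
{\bf The potential.} Let $\cA$ consist of all one-point subsets of $V$ and of all unions of $r$ different edges that meet a common edge. For $A\in\cA$ let
$$\Phi_A=\exp(-\theta L(A))\sum_F\theta^{|F|}w(F)\,,$$
where $F$ runs over all subsets of the set of tickets posted at one or more points of $A$. The potential is
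$$\Phi=\sum_{A\in\cA}\Phi_A+\sum_{v\in R}\exp(\rho L(v))\,.$$
We regard the first sum as expanded into terms indexed by $(A,F)$. For $v\in R$, let $\Phi(v)$ be $\exp(\rho L(v))$ plus the sum of the terms $(A,F)$ with $v\in T(F)$.

Issuing a ticket $\tau$ never increases $\Phi_A$. Indeed, if $\tau$ is posted at a point of $A$, then the sum over $F$ is multiplied by at most $1+\theta w(\tau)$, while $L(A)$ grows by at least $w(\tau)$. Without tickets we have $\Phi_A=1$. By (i) and (ii), $|V|\le n2^{2n^2}$ and $|\cA|\le |V|+2^{2n^2}(n2^{4n^2/r})^r$. At the start of the game we therefore have
\begin{equation}
\label{eq:start}
\Phi\le|\cA|+|V|\exp(2^{1-r/2})\le K/2\,.
\end{equation}

\medskip\noindent
{\bf The strategy.} If Maker claims a point of a pair, Breaker claims its mate. If he claims $x\in R$, she moves $x$ from $R$ to $M$ and performs three steps.
\begin{description}
\item[\it Step 1.] Every open edge $e$ with $e^\circ\cap M=\{x\}$ is issued its {\em second ticket}. It has support $e$ and target $\kappa_2$, and is posted at the points of $e\cap R$.

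\item[\it Step 2.] As long as there is an open edge $e$ whose newest ticket $\tau$ satisfies $|e\cap M|=\kappa(\tau)$, she chooses one and does the following.
\begin{enumerate}
\item[(a)] She replaces $T(\tau)$ by the current set $e\cap M$, removes from $R$ two points at which $\tau$ is posted, and makes them the pair of $e$. This edge, ticket, and pair are called {\em primary}.
\item[(b)] As long as some open edge $f$ contains at least $r$ points of primary pairs, she removes two points of $f$ from $R$ and makes them the pair of $f$. This edge and pair are called {\em secondary}.
\end{enumerate}

\item[\it Step 3.] She claims a point $y\in R$ with the largest $\Phi(y)$ and moves it to $B$. If $R$ is empty, she skips her move.
\end{description}
By Step 2, if $\tau$ is the newest ticket of an open edge $e$, then $|e\cap M|\le\kappa(\tau)$ at all times, and the inequality is strict when Maker is about to move. The strategy can get stuck only if the two points required in Step 2 do not exist. We prove two claims that hold up to the first such moment, and then deduce that this moment never comes.

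\medskip\noindent
{\bf Claim 1.} {\em At all times $\Phi\le K$, and $\theta L(A)\le 1$ for every $A\in\cA$.}

\medskip
The load of $v$ changes only while $v\in R$, and then $\exp(\rho L(v))\le\Phi$. So, as long as $\Phi\le K$ has held, all loads are at most $7n^2/\rho$, and $\theta L(A)\le 7rn^3\,2^{-r/2}\le 1$. It thus suffices to prove $\Phi\le K$, which we do by induction on the moves.

Changing a support in Step 2(a) changes no weight $w(F)$, because $e$ is disjoint from $B$ and $T(\tau)\cap M$ stays the same. Hence Step 2 does not increase $\Phi$. Step 3 decreases $\Phi$ by $\Phi(y)$ and increases no $\Phi(v)$. Moves inside the pairs have no effect.

Suppose now that Maker claims $x\in R$, and let $\mu=\max_{v\in R}\Phi(v)$ just before this move. Moving $x$ to $M$ increases $\Phi$ by at most $(\lambda-1)\mu$. To estimate the effect of Step 1, let $E$ be the set of edges that receive a second ticket. For $e\in E$, let $w_e\le 1$ be the weight of its first ticket just before Maker's move. These first tickets are posted at $x$. Their supports pairwise meet only in $x$, which was not yet in $M$, so the weight of any set of them was the product of their weights. The induction hypothesis, applied just before the move, gives
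$$K\ge\Phi_{\{x\}}\ge\exp(-1)\prod_{e\in E}(1+\theta w_e)\ge\exp(-1)\prod_{e\in E}2^{w_e}\,.$$
Hence $\sum_{e\in E}w_e\le 8n^2$. The second ticket of $e$ is issued with weight $\lambda^{1-3r}w_e\le 2^{2-3r}w_e$ and is posted at no more than $n$ points. If $\delta_v$ denotes the increase of $L(v)$ in Step 1, it follows that
$$\rho\sum_v\delta_v\le 32n^3\,2^{-r/2}\le\frac1{2n}\,.$$
Step 1 increases no $\Phi_A$, and $\exp(z)-1\le 2z$ for $0\le z\le 1$. So this step increases $\Phi$ by at most $\sum_v 2\rho\delta_v\mu\le\mu/n$.

Altogether, Maker's move and Step 1 increase $\Phi$ by at most $(\lambda-1+1/n)\mu=\mu$. In the first round $\mu\le\Phi\le K/2$ by~\eqref{eq:start}. In any later round, the preceding execution of Step 3 has decreased $\Phi$ by at least $\mu$. In both cases $\Phi\le K$ is preserved, which proves Claim 1.

\medskip\noindent
{\bf Claim 2.} {\em No edge ever meets $r$ secondary edges.}

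\medskip
Suppose that some edge does, and let $A\in\cA$ be the union of $r$ such secondary edges. Each of them contains at least $r$ points of primary pairs, and any two of them share at most one point. Thus $A$ contains at least $r^2-\binom r2>r^2/2$ points of primary pairs. The set $P$ of primary edges whose pair meets $A$ therefore has more than $r^2/4\ge n^{18/10}/4$ elements. The primary ticket of each edge of $P$ is posted at a point of $A$.

Let $k=\lceil n^{6/5}\rceil$. We choose $e_1,\ldots,e_k\in P$ one by one, so that each has fewer than $r$ points in the union $U$ of its predecessors. This is possible because $|U|\le kn$, and so by Theorem~\ref{thm:ST} the number of edges with at least $r$ points in $U$ is at most
$$C\left(\frac{(kn)^2}{r^3}+\frac{kn}{r}\right)=O(n^{17/10})<|P|\,.$$
Let $F$ be the set of primary tickets of $e_1,\ldots,e_k$. Every $\tau\in F$ satisfies $T(\tau)\subseteq M$ and $|T(\tau)|=\kappa(\tau)$. Consequently $T(F)\subseteq M$ and $|T(F)|\ge\kappa(F)-kr$. Since $kr\ge n^{21/10}$, we get
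$$\Phi_A\ge\exp(-1)\,\theta^k\lambda^{-kr}\ge 2^{kr-2}>K\,.$$
This contradicts Claim 1 and proves Claim 2.

\medskip
Let $e$ be an open edge. The pair of another edge has at most one point in $e$. Before each execution of Step 2(a), the edge $e$ contains fewer than $r$ points of primary pairs, by Step 2(b). So it never contains more than $r$ such points while it is open. By Claim 2 it contains fewer than $r$ points of secondary pairs. Hence at most $2r$ of its points lie in pairs, and
\begin{equation}
\label{eq:room}
|e\cap R|\ge (n-3r)-\kappa_2-2r=r\,.
\end{equation}
Thus Step 2(b) can always be carried out. The same holds for Step 2(a) when $\tau$ is a second ticket: the set $R$ only shrinks, so $\tau$ is posted at every point of $e\cap R$. If the newest ticket $\tau$ is a first ticket, then $e^\circ$ is disjoint from $M\cup B$, and so $|e^\circ\cap R|\ge 3r-2r\ge 2$. The strategy therefore never gets stuck.

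Maker cannot fill an edge that meets $B$ or has a pair, and by~\eqref{eq:room} every other edge has a free point. Hence Breaker wins.
\qed

Note that, by Theorem~\ref{thm:maker}, Maker wins on every non-empty $n$-uniform geometric hypergraph of minimum degree at least $n2^n$. This differs from the bound in (iii) only by a factor $2^{o(n)}$.

\section{Weak win number}
\label{sec:ww}

Let $W$ be the Lambert function, defined for $z>0$ by $W(z)\exp(W(z))=z$. It satisfies $W(z)=(1+o(1))\ln z$ as $z\to\infty$. Set
$$p=\frac{2W(n/2)}{n}\qquad\text{and}\qquad d_0=\frac{n\ln 2}{p}=(1+o(1))\,\frac{n^2}{2\log_2 n}\,.$$
The number $p$ is chosen so that $\ln(1/p)=pn/2$.

\subsection{Maker's strategy}

The upper bound in~\eqref{eq:beck} comes from applying Theorem~\ref{thm:maker} to all lines. Maker does better by restricting himself to lines whose constant coordinates are spread evenly over the classes.

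\begin{proposition}
\label{prp:upper}
$\ww(n)\le d_0+O(n)$.
\end{proposition}

\proof
Set
$$b=\left\lceil\frac{n\ln 2+3\ln n}{1+pn/2}\right\rceil,\qquad s=\left\lceil\frac bp\right\rceil,\qquad d=mb+s\,.$$
Then $b\le n$, $s\ge 2n$, and $d\le b(1+pn/2)/p+1=d_0+O(n)$. Let $\cF$ be the non-empty family of lines $\ell$ of $[n]^d$ with $s(\ell)=s$ and $b_i(\ell)=b$ for all $i\in[m]$, and let $V$ be its union.

Let $x$ be a cell of class $i$ of a line from $\cF$. Then $s+b$ coordinates of $x$ have a value in class $i$. By Fact~\ref{fact:lines}, any $s$ of them are the active coordinates of a line through $x$, and this line belongs to $\cF$. Using $b!\le\ee b(b/\ee)^b$, we see that the degree of $x$ in $\cF$ is at least
$$\binom{s+b}{b}\ge\frac{s^b}{b!}\ge\frac{(\ee/p)^b}{\ee b}=\frac{\exp(b(1+pn/2))}{\ee b}\ge\frac{n^32^n}{\ee b}\ge n2^n\,.$$
The middle cell of a line from $\cF$, if there is one, has degree at least $2^{s-1}\ge n2^n$, again by Fact~\ref{fact:lines}. Counting incidences gives $|\cF|\ge 2^n|V|$. By Theorem~\ref{thm:maker} Maker wins on $\cF$, and hence he wins the $n^d$ game.
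\qed

\subsection{Breaker's strategy}

Discarding the cells of a line whose class is frequent among its constant coordinates is Beck's way of reducing degrees~\cite[Section 12]{beck-2008}. We use it at two scales, one for each degree condition of Theorem~\ref{thm:criterion}.

\begin{proposition}
\label{prp:lower}
If $d\le(1-20r/n)\,d_0$, then Breaker wins the $n^d$ game.
\end{proposition}

\proof
For every line $\ell$, order the classes so that the numbers $b_i(\ell)$ are non-decreasing. Delete from $\ell$ the cells of the last $r$ classes, and the middle cell if there is one. Declare the $4r$ cells of the first $2r$ classes to be light. The shortened lines form a geometric hypergraph $\cF$, and it suffices to verify the conditions of Theorem~\ref{thm:criterion}.

(i) Every edge has $2(m-r)\ge n-3r$ cells. Since $d\le n^2/\log_2 n$, there are at most $(n+2)^d\le 2^{2n^2}$ edges.

(ii) Let $x$ be a cell of class $i$ of $\ell$. By Fact~\ref{fact:lines}, the line $\ell$ is determined by $x$, by $i$, and by the set of the $b_i(\ell)$ constant coordinates with a value in class $i$. If $x$ was not deleted from $\ell$, then $rb_i(\ell)\le d$. So $x$ lies in at most $m(d+1)^{d/r}\le 2^{4n^2/r}$ edges.

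(iii) Fix a cell $x$, a class $i$, and an integer $b$ with $0\le b<d$. Suppose that $x$ is a light cell of class $i$ of some line $\ell$ with $b_i(\ell)=b$. Exactly $s+b$ coordinates of $x$ have a value in class $i$, where $s=s(\ell)$. Hence $s$ is the same for all such lines, and there are at most $\binom{s+b}{b}$ of them. Since $x$ is light,
$$s+(m-2r)b\le d\,.$$
Let $\eta=5r/n$, so that $m-2r\ge(1-\eta)n/2$, $p\le\eta$, and $pd\le(1-4\eta)n\ln 2$. From $\binom{s+b}{b}p^b(1-p)^s\le 1$ we obtain
$$\ln\binom{s+b}{b}\le\frac{bpn}{2}+\frac{sp}{1-p}\le\frac{pd}{1-\eta}\le(1-3\eta)\,n\ln 2=(n-15r)\ln 2\,.$$
Summing over $i$ and $b$, we conclude that $x$ is light for at most $md\,2^{n-15r}\le 2^{n-12r}$ edges.
\qed

Propositions~\ref{prp:upper} and~\ref{prp:lower} together give our main result.

\begin{theorem}
\label{thm:ww}
As $n\to\infty$,
$$\ww(n)=\left(1+O(n^{-1/10})\right)\frac{n^2\ln 2}{2W(n/2)}=(1+o(1))\,\frac{n^2}{2\log_2 n}\,.$$
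\end{theorem}

Since $[n]^d$ embeds into $[n]^{d+1}$, Maker wins in every dimension $d\ge\ww(n)$. If $d<\ww(n)$, then either player of ordinary Tic-Tac-Toe can avoid losing by following Breaker's strategy. So the ordinary $n^d$ game is a draw up to dimension $(1-o(1))\,n^2/(2\log_2 n)$, which is eight times the range given by~\eqref{eq:beck}.

\begin{remark}
If only the combinatorial lines are winning, that is, the lines whose active coordinates all run in the same direction, then the weak win number is $(1+O(n^{-1/10}))\,n^2\ln 2/W(n)=(1+o(1))\,n^2/\log_2 n$.
\end{remark}

To see this, let each of the $n$ values form its own class, and replace both $m$ and $n/2$ by $n$ in this section. In the proof of Proposition~\ref{prp:lower}, delete the last $r$ classes and declare the first $4r$ classes light. The estimates remain valid because now $d\le 3n^2/(2\log_2 n)$ and $n-4r\ge(1-\eta)n$.

\section{Pairings}
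\label{sec:pairings}

In this section $n\ge 2$ is arbitrary and $\beta=1+2/n$. Twice the number of lines divided by the number of cells equals $\beta^d-1$. We construct weights for Lemma~\ref{lem:hall} in two stages. The lines with several active coordinates are sent to the classes missing from their constant coordinates, an idea that also underlies the earlier linear bounds, cf.~\cite{beck-2008}. The residual lines, those parallel to an axis, then level out the weights exactly. Their weights come from the differences of a Doob martingale, but we verify everything directly.

\begin{lemma}
\label{lem:weights}
If $d\le n/2$, then every line of $[n]^d$ can distribute non-negative weights of sum $2$ among its cells so that every cell receives exactly $\beta^d-1$.
\end{lemma}

\proof
Note that $d\le m$. For a cell $x$ and $0\le t\le d$, let $u_t$, $a_t$, and $c_t$ be the numbers of classes that occur among $x_1,\ldots,x_t$ not at all, exactly once, and at least twice, respectively. Thus $u_t+a_t+c_t=m$. Define
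$$h_t(x)=\frac{(m+1)\beta^{d-t}-a_t}{u_t+1}\,.$$
Then $h_0(x)=\beta^d$ and $h_d(x)=1+c_d/(u_d+1)$.

Let $\ell$ be a line with $s(\ell)\ge 2$, and let $j$ be the number of classes $i$ with $b_i(\ell)=0$. Since $d\le m$, we have $j>0$. The line $\ell$ gives weight $1/j$ to each of its $2j$ cells of these classes. By Fact~\ref{fact:lines}, a cell $x$ receives weight from exactly one such line for each class that occurs in $x$ at least twice, namely from the line whose active coordinates are all the coordinates of $x$ with a value in this class. For this line $j=u_d+1$. So far, $x$ has thus received $c_d/(u_d+1)=h_d(x)-1$.

A line whose only active coordinate is $t$ gives to each of its cells $x$ the weight
$$q_t(x)=h_{t-1}(x)-h_t(x)\,.$$
Every cell $x$ lies on one such line for each $t\in[d]$, so its total weight is $h_d(x)-1+\sum_t q_t(x)=\beta^d-1$. It remains to show that the weights $q_t$ sum to $2$ along the line and are non-negative.

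Fix $t$ and all coordinates other than $x_t$. Write $u,a,c$ for $u_{t-1},a_{t-1},c_{t-1}$, and let $N=(m+1)\beta^{d-t}$. Then $u\ge m-t+1\ge 1$, the number $h_{t-1}=(\beta N-a)/(u+1)$ does not depend on $x_t$, and
$$h_t=\begin{cases}
(N-a-1)/u; & \text{for the $2u$ values $x_t$ in a new class},\\
(N-a+1)/(u+1); & \text{for the $2a$ values in a class seen once},\\
(N-a)/(u+1); & \text{for the other $n-2u-2a$ values}.
\end{cases}$$
Therefore
\begin{align*}
\sum_{x_t=1}^n h_t&=2(N-a-1)+\frac{(n-2u)(N-a)+2a}{u+1}\\
&=\frac{(n+2)N-na}{u+1}-2=nh_{t-1}-2\,,
\end{align*}
and the weights on the line indeed sum to $2$.

Set $g=(\beta-1)N=2N/n$, and note that $g\ge 1$. In the second and the third case above, $q_t\ge(g-1)/(u+1)\ge 0$. In the first case we use $n/2-u\le a+c+1/2$ and $a+2c\le t-1$ to get
\begin{align*}
u(u+1)\,q_t&=a+u+1-g\,(n/2-u)\\
&\ge m+1-c-g\,(a+c+1/2)\ge m+1-gt\,.
\end{align*}
Since $j\beta\le j+1$ for $j\le n/2$, we have $t\beta^{d-t}\le d\le n/2$. Hence $gt\le m+1$, and $q_t\ge 0$ in this case as well.
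\qed

\begin{theorem}
\label{thm:pairing}
If $n\ge 2$ and $d\ge 1$, then the $n^d$ game has a pairing if and only if it has at least twice as many cells as lines, that is, if and only if
$$n\ge\frac{2}{2^{1/d}-1}\,.$$
\end{theorem}

\proof
Both forms of the condition are equivalent to $\beta^d\le 2$. The condition is necessary because the pairs are disjoint and no pair lies on two lines. Conversely, if $\beta^d\le 2$, then $1+2d/n\le 2$ by Bernoulli's inequality, so $d\le n/2$. In the weighting of Lemma~\ref{lem:weights} every cell receives $\beta^d-1\le 1$, and Lemma~\ref{lem:hall} gives a pairing.
\qed

\section{Concluding remarks}
\label{sec:concluding}

The results above leave the following questions open.

\begin{enumerate}
\item The gap between Propositions~\ref{prp:upper} and~\ref{prp:lower} is $O(n^{19/10}/\log n)$, and we did not optimize the exponent. Is $\ww(n)=d_0+O(n^{1+\varepsilon})$ for every $\varepsilon>0$?

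\item Apart from the fact that two edges share at most one point, the proof of Theorem~\ref{thm:criterion} uses geometry only in Claim 2. Does the theorem hold for all hypergraphs with this intersection property?

\item By Lemma~\ref{lem:weights}, if $d\le n/2$, then no family of lines has more lines per covered cell than the family of all lines. This fails for the family in the proof of Proposition~\ref{prp:upper}, where $d$ is of order $n^2/\log n$. In which dimension does it first fail?

\item Theorem~\ref{thm:ww} gives no upper bound on the dimension in which the first player wins ordinary Tic-Tac-Toe, since there he must complete a line before his opponent does. Is this dimension bounded by a polynomial in $n$?
\end{enumerate}

\end{document}
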